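# A conformally invariant sphere theorem in dimensions five and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed simply connected manifold of dimension $n\ge5$ is diffeomorphic to $S^n$ if the $L^{n/2}$ norm of its Weyl tensor is small in terms of its positive Yamabe constant. Nothing is assumed about the Ricci tensor. This is a stable form of Kuiper's theorem, and a higher-dimensional counterpart of the four-dimensional theorems of Chang–Gursky–Yang and Chen–Zhu.

## 1. Introduction

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold, with Weyl tensor $W$, scalar curvature $R$ and conformal Laplacian $L=-\frac{4(n-1)}{n-2}\Delta+R$. Its two basic conformal invariants are $\|W\|_{L^{n/2}}$ and the Yamabe constant
$$Y=\inf_{u\ne0}\frac{\int uLu}{\|u\|^2_{L^{2n/(n-2)}}}\le Y(S^n).$$
Kuiper [K] proved that a simply connected $M$ with $W=0$, $n\geq4$, is a sphere. We show that this is stable when $Y$ is bounded below by a positive constant.

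**Theorem.** *For every $n\ge5$ there is $\varepsilon_n>0$ with the following property. Suppose that $Y>0$ and*
$$\|W\|_{L^{n/2}}\le\varepsilon_n\,Y^{1+n/2}.$$
*Then $M$ has a covering space homeomorphic to an open subset of $S^n$. If $\pi_1(M)$ is finite, the universal cover of $M$ is diffeomorphic to the standard $S^n$.*

Thus on every other closed simply connected manifold, including every exotic sphere, all Yamabe-positive metrics satisfy $\|W\|_{L^{n/2}}>\varepsilon_nY^{1+n/2}$.

The threshold must depend on $Y$. Products of collapsing Berger three-spheres with $S^{n-3}$ have $Y>0$ and $\|W\|_{L^{n/2}}\to0$. We do not claim that the exponent $1+n/2$ is optimal.

**Previous results.**

- For $W=0$ and $Y>0$, Schoen and Yau [SY] showed that $M$ is covered by a domain in $S^n$; see also [LUY].
- In dimension four, Chang, Gursky and Yang [CGY] proved a sharp conformally invariant sphere theorem. Chen and Zhu [CZ] classified the manifolds with $\|W\|_{L^2}<cY$, with sharp $c$. See Lai [La] for recent gap theorems. These works use the four-dimensional Gauss–Bonnet formula or the four-dimensional description of positive isotropic curvature.
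- For $n\ge5$, the sphere theorems of Hebey–Vaugon [HV] and Chen–Wei–Ye [CWY] also require the trace-free Ricci tensor to be small. Akutagawa's pinching theorem [A] assumes an additional integral curvature bound.
- With a hypothesis on $W$ and $Y$ alone, Bour and Carron [BC] proved that the middle Betti number vanishes in even dimensions.

To my knowledge, no sphere theorem involving only $W$ and $Y$, even up to homotopy, was known for $n\ge5$ beyond the case $W=0$.

**Method.** The starting point is the idea of Avalos, Cogo and Royo Abrego [ACR]. They fix the conformal gauge by a scalar equation that makes $R$ a convenient function rather than a constant. Ellipticity of the Weyl tensor modulo gauge then gives better local representatives, which they assemble globally. They use this to prove regularity.

Here we choose the gauge so that $R\ge1+|W/\varepsilon|^{n/2}$, in the spirit also of Gursky [G]. This makes the critical hypothesis subcritical. We then construct almost conformally flat charts at all scales (§§3–6). The charts must have holes, because $M$ may contain many small necks. As in [SY], superharmonicity of the conformal factor controls the holes. A Reifenberg-type construction, as in [CC], assembles the charts (§7).

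From now on $n\ge5$, $a=(n-2)/2$ and $\alpha=1/20$.

## 2. The gauge

**Lemma 1.** *There is $c=c(n)>0$ such that, if $\|W\|_{L^{n/2}}\le c\,\varepsilon Y$, some conformal metric satisfies $R\ge1+|W/\varepsilon|^{n/2}$.*

*Proof.* Using a first eigenfunction of $L$, assume $R>0$. Put $p=\frac{n+2}{n-2}$ and $\|u\|_L^2=\int uLu$. Choose a smooth $f>|W/\varepsilon|^{n/2}$ with $\int f\le(2cY)^{n/2}$.

Small and large constants are sub- and supersolutions of $Lu_0=f/u_0$. So this equation has a smooth positive solution, and $\|u_0\|_L^2=\int f$.

On the ball $\|u\|_L\le2\|u_0\|_L$, the map $u\mapsto u_0+L^{-1}(u_+^p)$ has Lipschitz constant at most
$$CY^{-(p+1)/2}\|u_0\|_L^{p-1}\le Cc^{n/(n-2)}.$$
For small $c$ it has a fixed point $u\ge u_0$, which is smooth by Brezis–Kato regularity. Then $Lu\ge u^p+f/u$. The metric $u^{4/(n-2)}g$ has scalar curvature at least $1+fu^{-p-1}$, while $|W|^{n/2}$ is multiplied by $u^{-p-1}$. ∎

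We fix this metric, with $\varepsilon$ to be chosen. We use only
$$R\ge1,\qquad |W|\le\varepsilon R^{2/5}.\tag{1}$$

## 3. Charts with holes

**Conventions.** In each lemma, $B\Subset D$ is a fixed pair of Euclidean balls. Large constants $C$ and small constants $c,\theta$ depend only on $n$ and this pair. An estimate *at scale $r$* is one made after dilating balls of radius $r$ to unit size. We write $j^k$ for a $k$-jet.

We use the Morrey norms
$$[F]_D=\sup_{x,\ \rho\le1}\rho^{1-\alpha}\Big(\rho^{-n}\int_{D\cap B_\rho(x)}|F|^2\Big)^{1/2},\qquad \|f\|_k=\|f\|_{C^{k-1}}+[\nabla^kf].$$
Dyadic summation gives
$$\int_{B_\rho(y)}\frac{|F(z)|}{|z-y|^{n-1}}\,dz\le C\rho^\alpha[F].\tag{2}$$
In particular, $[\nabla^kf]$ controls the $\alpha$-Hölder seminorm of $\nabla^{k-1}f$ on a ball. Likewise the Newton potential of $|F|^2$ is at most $C[F]^2$, so Schur's test gives
$$\int_B|F|^2\phi^2\le C[F]^2\|\phi\|_{H^1(B)}^2.\tag{3}$$
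The maximal operator $\mathcal M$ and Calderón–Zygmund operators are bounded for these norms on bounded sets [CF].

**Definition.** A *chart* $q=(h,U,\Psi)$ on a ball $D$ consists of a smooth trace-free symmetric matrix function $h$ on all of $D$, an open set $U\subset D$, and a local diffeomorphism $\Psi:U\to M$ with
$$\Psi^*g=\lambda^2(I+h),\qquad\lambda>0.$$
Set $\lambda=\infty$ off $U$.

- The *error* of $q$ is $\|h\|_2$. It is always assumed small.
- The chart has *height $t$* if $\{\lambda\le s\}$ is closed in $D$ for every $s<t$.
- A *link* from $q$ to $q'$ at $x\in U$ is a germ $T$ at $x$ with $\Psi'\circ T=\Psi$. It is determined by $T(x)$. It is a *$\kappa$-link* if $|j^2_x(T-\mathrm{id})|\le\kappa$.
- The chart is *$\eta$-separated* if every $\eta$-link from $q$ to itself is the identity.

We pull charts back by diffeomorphisms, renormalizing the metric to have trace $n$. Pulling back by a Möbius map from a fixed compact family changes error, height and separation by bounded factors, away from the pole.

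Let $\mathcal S\xi=D\xi+D\xi^T-\frac2n(\operatorname{div}\xi)I$. Pulling back by $\Phi=\mathrm{id}+\xi$ replaces $h$ by
$$h\circ\Phi+\mathcal S\xi+Q,\qquad\|Q\|_2\le C(\|h\|_2+\|\xi\|_3)^2.\tag{4}$$
If $\|\xi\|_3\le c\eta$, height and separation change by at most a factor $2$.

A link between charts of error at most $e$ is conformal for their metrics. If its 2-jet lies in a fixed compact set of invertible jets, that jet is therefore within $Ce$ of a Möbius jet.

**Lemma 2.** *Let $q$ have height $t$ on $D$, and put $w=\min(\lambda,t)^a$. Let $B'\subset B$ be a ball of radius $\rho$.*

*(a) The mean of $w$ on $B'$ is at most $C\inf_{B'}w$.*

*(b) For $y\in B'$ and $s\le t$, the set of $z\in B'$ with $[y,z]\not\subset\{\lambda<s\}$ has measure at most $C(\lambda(y)/s)^a|B'|$.*

*(c) We have $\int_{B'\cap\{\lambda<t/2\}}\big(|\nabla\log\lambda|^2+\lambda^2R\circ\Psi\big)\le C\rho^{n-2}$.*

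*(d) Let $r\le\rho$. The set of $z\in B'$ such that $w\ge\Lambda\inf_{B'}w$ throughout $B'\cap B_r(z)$ is covered by balls whose radii satisfy $\sum r_j^{n-2}\le C\Lambda^{-1}\rho^{n-2}\log(2\rho/r)$.*

*Proof.* For divergence-form operators with Lipschitz coefficients on a ball, the Green function and its gradient are $O(|x-y|^{2-n})$ and $O(|x-y|^{1-n})$. The Green function satisfies the matching lower bound in the interior [GW].

Put $\gamma=I+h$. By (2), a Neumann series solves $L_\gamma\varphi=0$ with $\|\varphi-1\|_{C^1}\le C\|h\|_2$. The function
$$\tilde w=\min\big(\lambda^a/\varphi,\,(3t/4)^a\big)$$
is comparable to $w$, and it is locally Lipschitz by the height condition. Conformal covariance of $L$ gives
$$-\operatorname{div}_\gamma(\varphi^2\nabla\tilde w)\ge c\,\lambda^2(R\circ\Psi)\,\tilde w\,\mathbf 1_{\{\lambda<t/2\}}.$$
Part (a) is the weak Harnack inequality. Part (c) follows by testing with $\zeta^2/\tilde w$, where $\zeta$ is a cutoff.

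On a slightly enlarged ball, write $\tilde w$ as a nonnegative solution plus the Green potential of a measure $\mu\geq0$. The gradient bound and the identity $|x|^{1-n}*|x|^{1-n}=C|x|^{2-n}$ give
$$\int_{B'}|\nabla\tilde w|\,|z-y|^{1-n}dz\le C\tilde w(y).$$
In polar coordinates about $y$ this gives (b).

For (d) we may assume that $\Lambda$ is large. Average the Riesz decomposition over $B'\cap B_r(z)$. For some dyadic $r'\in[r,C\rho]$ we obtain
$$\mu(B_{r'}(z))\ge c\Lambda\, r'^{\,n-2}\inf_{B'}w\big/\log(2\rho/r).$$
Here $\mu$ is restricted to an intermediate ball, where its mass is at most $C\rho^{n-2}\inf_{B'}w$. Vitali's covering lemma gives (d). ∎

The proofs of (a) and (b) also apply to ordinary nonnegative Lipschitz superharmonic functions.

By (1), we have $|W(I+h)|\le C\varepsilon\lambda^{6/5}(\lambda^2R\circ\Psi)^{2/5}$ on $U$. So (c) and Hölder's inequality give the subcritical bound
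$$[W(I+h)]_{B\cap\{\lambda<t/2\}}\le C\varepsilon t^{6/5}.\tag{5}$$

**Whitney covers.** Given a nonempty compact $G\subset\bar B$ and a small $r_0>0$, cover $\bar B$ by finitely many balls $B_j$ with centers $x_j\in\bar B$ and radii
$$r_j=c\max(r_0,\operatorname{dist}(x_j,G)),\qquad c\le10^{-3}.$$
We arrange that the balls $100B_j$ have bounded overlap and lie in a fixed ball compactly contained in $D$. We take a partition of unity $\chi_j\in C_c^\infty(B_j)$ with bounded derivatives at scale $r_j$. Applying Lemma 2(a) along a chain of boundedly many balls gives
$$\operatorname{mean}_{10B_j}w\le C\sup_Gw.\tag{6}$$

**Lemma 3 (extension).** *Let $q$ have height $s$ on $D$, and let $f$ be smooth on $\{\lambda<s\}$. There is a smooth $\tilde f$ on $B$ that equals $f$ on $B\cap\{\lambda<\theta s\}$ and satisfies $[\nabla^3\tilde f]_B\le C[\nabla^3f]_{\{\lambda<s\}}$.*

*Proof.* Put $F=|\nabla^3f|\mathbf 1_{\{\lambda<s\}}$ and $G=\bar B\cap\{\lambda\le\theta s\}$, which we may assume nonempty. Take a Whitney cover with $r_0$ so small that the balls meeting $G$ lie in $\{\lambda<2\theta s\}$.

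By (6), we can choose $y_j\in B_j$ with $\lambda(y_j)\le C\theta s$ and
$$\int_{10B_j}F\,|z-y_j|^{1-n}dz\le Cr_j\operatorname{mean}_{10B_j}F.$$
Let $f_j=f$ if $B_j$ meets $G$. Otherwise let $f_j$ be the quadratic Taylor polynomial of $f$ at $y_j$.

Let $x\in B_i\cap B_j$. By Lemma 2(b), we can join $y_i$ to $y_j$ by two segments in $\{\lambda<s\}$ along which $\int F\le Cr_j\mathcal MF(x)$. If one of the two balls meets $G$, we can join $x$ to these points in the same way. Taylor's formula along these paths gives
$$|\nabla^k(f_i-f_j)(x)|\le Cr_j^{3-k}\mathcal MF(x),\qquad k\le3.$$
So $\tilde f=\sum\chi_jf_j$ satisfies $|\nabla^3\tilde f|\le C\mathcal MF$. ∎

**Lemma 4 (comparison).** *Let $q,q'$ be $\eta$-separated charts on $D$ of height $t$ and error at most $e\le\theta\eta$, where $\eta\le1$. Suppose there is an $e$-link at some $x\in B$ with $\lambda(x)<\theta t$. Then it extends to a smooth map $T$ on $B$ with $\|T-\mathrm{id}\|_3\le Ce$. This map is a link at every $y\in B$ with $\lambda(y)<\theta t$ or $\lambda'(Ty)<\theta t$.*

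*Proof.* Fix balls $B\Subset B^1\Subset B^2\Subset B^3\Subset D$. Let $O$ be the open set of points of $B^3\cap\{\lambda<t/2\}$ carrying a link with $|j^2(T-\mathrm{id})|<c\eta$.

By separation of $q'$, these links are unique, so they define a smooth map $T$ on $O$. By separation of $q$, this map is injective. Put $f=T-\mathrm{id}$. Since $q'$ has height $t$, the map $T$ continues to any limit point in $B^3\cap\{\lambda<t/2\}$ that is approached with $|j^2f|\le c\eta/2$.

Write $T^*(I+h')=\exp(2\omega)(I+h)$. The transformation law for Christoffel symbols expresses $\nabla^2T$ through $d\omega$, and gives $|d\omega|\le C(|\nabla^2f|+e)$. The law for the Schouten tensor expresses $\nabla^2\omega$ through $d\omega$ and the two curvatures. Hence
$$|\nabla^3f|\le C(|j^2f|+V),\qquad V=e+|\nabla^2h|+|\nabla^2h'|\circ T.\tag{7}$$

Let $y\in O$ have $\lambda(y)/t$ and $|j^2_yf|/\eta$ small. Let $B'\subset B^3$ be a ball of radius $\rho$ containing $y$. Consider the union of the segments from $y$ that lie in $O\cap B'$. There $T$ is injective, has Jacobian at least $1/2$, and satisfies $|Tz-Ty|\le2|z-y|$. By a change of variables and (2), the integral of $V|z-y|^{1-n}$ over this set is at most $Ce\rho^\alpha$.

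Apply Lemma 2(b), and apply Gronwall's inequality to (7) along rays. For all $z\in B'$ outside a set of measure $4^{-n}|B'|$, we get $[y,z]\subset O$ and
$$|j_z^2f|\le(1+C\rho)|j^2_yf|+Ce\rho^\alpha.\tag{8}$$

Now let $y^*\in B^2$ satisfy $\lambda(y^*)<\theta_1t$, with $\theta_1$ small. Take a ball $B'_0\subset B^3$ containing $y_0=x$ and $y^*$, and put $B'_k=y^*+2^{-k}(B_0'-y^*)$. By Lemma 2(a), we can successively choose $y_{k+1}\in B'_{k+1}$ that is nonexceptional for $(y_k,B_k')$ and has $\lambda(y_{k+1})\le C\lambda(y^*)$. Iterating (8) shows that $y^*\in O$ and $|j^2_{y^*}f|\le Ce$.

The same construction joins any two such points by a path in $O$ of length comparable to their distance. Thus $T$ is $C$-Lipschitz on $B^2\cap\{\lambda<\theta_1t\}$, and (7) gives $[\nabla^3f]\le Ce$ there. Lemma 3 extends $f$ to $B^1$, leaving it unchanged on $\{\lambda<2\theta t\}$. Since $|j^2_xf|\le e$, the extension has $\|f\|_3\le Ce$.

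Finally, suppose $y\in B$ and $\lambda'(Ty)<\theta t$. The same argument for $(q',q)$ gives a $Ce$-link from $Ty$ to a point $z\in B^1$ with $\lambda(z)<2\theta t$. Uniqueness of links gives $Tz=Ty$, so $z=y$. ∎

The next lemma is the only further use of the size of $Y$.

**Lemma 5 (separation).** *There is $c_*>0$ such that the following holds with $\eta=c_*Y^{n/2}$. Let $q$ be an $\eta'$-separated chart on $D$ of height $t$ and error at most $\theta\eta'$, where $\eta'\le\eta$. Then its restriction to $B\cap\{\lambda<\theta t\}$ is $2\eta$-separated.*

*Proof.* Suppose there is a nontrivial $2\eta$-link at a point $x$ of this set. Approximate its 2-jet by that of a Möbius map $m$, and apply Lemma 4 to $q$ and $q\circ m$. On a ball larger than $B$ we get a map $S$ with $\|S-\mathrm{id}\|_{C^2}\le C\eta$ and $\Psi\circ S=\Psi$ on $\{\lambda<\theta_1t\}$.

The fixed set of $S$ is open and closed in $\{\lambda<\theta_1t\}$, and it does not contain $x$. By Lemma 2(b), $S$ has no fixed point in $\{\lambda<\theta_2t\}$ for a suitable $\theta_2$.

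Put $\nu=\lfloor c/\eta\rfloor$. The first $\nu$ iterates of $S$ are $C^1$-close to the identity and change $\lambda$ by at most a factor $2$. Each point of $Z=B\cap\{\lambda<\theta_2t/8\}$ has $\nu$ distinct iterates. Indeed, if $S^kz=z$, then the injective map $\sum_{j<k}S^j$ takes the same value at $z$ and $Sz$. For small $\theta$, Lemma 2(a) gives $|Z|\ge|B|/2$.

By Lemma 2(c), there is a Lipschitz function $f$, compactly supported in $U$, with $\|f\|_{H^1}\le C$ and $f=1$ on all these iterates of $Z$. Define a function on $M$ by
$$u(p)=\Big(\sum_{\Psi(y)=p}\lambda(y)^{-2a}f(y)^2\Big)^{1/2}.$$
Cauchy–Schwarz and conformal covariance give $\int uLu\le\int fL_{I+h}f\le C$. On the other hand,
$$\int_Mu^{2n/(n-2)}=\int_U\lambda^{-2a}f^2\,(u\circ\Psi)^{2/a}\lambda^n\,dv_{I+h}\ge c\,\nu^{1/a}.$$
Thus $Y\le C\nu^{-2/n}\le Cc_*^{2/n}Y$, which is false for small $c_*$. ∎

From now on $\eta$ is the number given by Lemma 5 for the pair $B_{150}\Subset B_{170}$.

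## 4. Linear theory

Let $\mathcal Wh$ and $P(h)$ be the linearized Weyl and Schouten tensors at the flat metric. Then $\mathcal W\mathcal S=0$. Let $\mathfrak g=\ker\mathcal S$ be the space of conformal Killing fields.

For a vector field $\xi$, let $k_x\xi\in\mathfrak g$ have the same value, curl, divergence and gradient of divergence at $x$ as $\xi$. Define a $\mathfrak g$-valued one-form $\mathcal A(h)$, the linearized Cartan connection, as follows. With $z=y-x$,
$$\mathcal A_l(x)(y)^i=\tfrac12h_{il}+\tfrac12(\partial_jh_{il}-\partial_ih_{jl})z_j+P_{lj}z_jz_i-\tfrac12|z|^2P_{li}.$$
Differentiation and the contracted Bianchi identity give
$$d(k_x\xi)=\mathcal A(\mathcal S\xi),\qquad d\mathcal A(h)=\mathcal Wh\star z+\nabla\mathcal Wh\star z\star z,\tag{9}$$
where $\star$ denotes contractions with constant coefficients. We also use the classical identities behind the conformal Korn inequality:

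**(K)** $\nabla^3\xi$ is a fixed linear function of $\nabla^2\mathcal S\xi$, and $j^2_x(\xi-k_x\xi)$ is a fixed linear function of $j^1_x\mathcal S\xi$.

**Lemma 6.** *For smooth trace-free symmetric $h$ on $D$, there is a smooth $\xi$ on $B$ with*
$$\|h-\mathcal S\xi\|_2\le C[\mathcal Wh]_D,\qquad\|h-\mathcal S\xi\|_{H^2(B)}\le C\|\mathcal Wh\|_{L^2(D)}.$$

*Proof.* Let $\mathcal R$ be the cone homotopy operator, averaged over vertices in $B$ with a smooth weight. It satisfies $d\mathcal R+\mathcal Rd=\mathrm{id}$ on one-forms, and it is pseudodifferential of order $-1$ [CM].

Put $\xi(x)=(\mathcal R\mathcal A)(x)(x)$. We have $2\mathcal A_l(x)(x)^i=h_{il}$. Hence $h-\mathcal S\xi$ is twice the trace-free symmetric part of $(\mathcal Rd\mathcal A)(x)(x)$.

By (9), this expression is obtained by applying $\mathcal R$ to $\mathcal Wh$ and $\nabla\mathcal Wh$, with the kernel multiplied by monomials in $x-x'$ of degrees one and two respectively. Each degree lowers the order by one. So $h-\mathcal S\xi$ is an operator of order $-2$ applied to $\mathcal Wh$. ∎

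**Gluing.** Consider a cover by balls $B_j$ of bounded overlap, in which intersecting balls have comparable radii. Let $\chi_j$ be a partition of unity as above. Given tensors $h_j$ on $B_j$ and fields $\xi_{ij}=-\xi_{ji}$ on $B_i\cap B_j$, define
$$\tilde h=\sum_i\chi_i\Big(h_i+\mathcal S\sum_j\chi_j\xi_{ij}\Big).\tag{10}$$

**Lemma 7.** *(a) On an open set where $h_j=h-\mathcal S\xi_j$ and $\xi_{ij}=\xi_i-\xi_j$, we have $\tilde h=h-\mathcal S\sum\chi_j\xi_j$.*

*(b) Suppose $\xi_{ij}=k_{ij}+\zeta_{ij}$ with $k_{ij}=-k_{ji}\in\mathfrak g$. At a point of $B_l$, and at the scale of $B_l$,*
$$|\mathcal W\tilde h|\le C\sum_{i,j}\Big(|j^2h_i|+|j^3\zeta_{ij}|+|j^2(k_{ij}+k_{jl}+k_{li})|\Big).$$
*The sum runs over the balls containing the point.*

*Proof.* Part (a) is immediate. For (b), write $k_{ij}=k_{il}+k_{lj}+(k_{ij}+k_{jl}+k_{li})$. The first term contributes $\mathcal Sk_{il}=0$ to (10). The second contributes $\mathcal S\sum_j\chi_jk_{lj}$, which $\mathcal W$ annihilates. ∎

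## 5. A quantitative Liouville lemma

**Lemma 8.** *Let $X$ be Hausdorff and let $\pi:X\to\mathbb R^n$ be a local homeomorphism. Let $v:X\to[0,1)$ be smooth and superharmonic, with $|\nabla v|\le b$. Suppose that each segment starting at a point $\pi(p)$ lifts from $p$, unless $v\to1$ along its maximal partial lift.*

*Then there is $c=c(n,b)>0$ such that, for every $\ell\ge1$, the map $\pi$ is injective on each component of $X'=\{v<c/\ell\}\cap\pi^{-1}(B_\ell)$.*

*Proof.* Let $p\in X'$ and $x=\pi(p)$. Let $V_p$ be the open set of $y\in B_{2\ell}$ for which $[x,y]$ lifts from $p$, and let $s_p:V_p\to X$ be the resulting section. The function
$$f_p(y)=\int_0^1v\big(s_p(x+\mu(y-x))\big)\,d\mu$$
is superharmonic on $V_p$, and $f_p(x)=v(p)$.

A lift that cannot be completed contains a piece of length $1/(4b)$ on which $v\ge1/2$. Hence $\liminf f_p\ge1/(24b\ell)$ at $B_{2\ell}\cap\partial V_p$. So $F_p=\min(1,50b\ell f_p)$, extended by $1$, is superharmonic on all of $B_{2\ell}$, and $F_p(x)\le50bc$.

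Fix a small $\kappa=\kappa(n)$ and put $Z_p=B_\ell\cap\{F_p<\kappa\}$. For small $c$, this set contains $x$, and by Lemma 2(a) it occupies at least $90\%$ of $B_\ell$.

Apply Lemma 2(b) to $F_p+F_{p'}$. It shows that $Z_p\cap Z_{p'}$ lies in one component of $V_p\cap V_{p'}$. Therefore $s_p$ and $s_{p'}$ agree either everywhere or nowhere on $Z_p\cap Z_{p'}$. Write $p\sim p'$ in the first case.

This is an equivalence relation, since any three of the sets $Z_p$ intersect. Its classes are open, since for $p'$ near $p$ both sections take the value $p'$ at $\pi(p')$. So all points of one component of $X'$ are equivalent. If $p\sim p'$ lie over the same point $x$, then $p=s_p(x)=s_{p'}(x)=p'$. ∎

## 6. Existence of charts at all scales

Put $e(t)=\delta t^{6/5}$. A *standard chart of height $t$* is an $\eta$-separated chart on a ball of radius $100$, with height $t$ and error at most $e(t)$.

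A *frame* is the 2-jet at $0$ of a map $\exp_p\circ\, m$. Here $T_pM$ is identified isometrically with $\mathbb R^n$, and $m$ is a Möbius map with $m(0)=0$. The *size* of the frame is the conformal factor $|m'(0)|$. Consider the statement

**P(t):** *Every frame of size less than $t$ is the 2-jet of a standard chart of height $t$ at its center.*

A quadratic change of coordinates makes any metric Euclidean to first order at a point. So P($t$) has the following consequence.

**(∗)** If $q$ is any chart of error at most $e'$ and $\lambda(y)<t$, there is a $Ce'$-link at $y$ from $q$ to a standard chart of height $t$ centered at $y$.

**Proposition 9.** *Given $t_*$, there is $c=c(n,t_*)>0$ such that, if $\delta\le c\eta$ and $\varepsilon\le c\delta$, then P($t$) holds for all $0<t\le t_*$.*

### Step 0. Small heights, and the setup

Let $t$ be small depending on $(M,g)$ and $\delta$. Take $\Psi=\exp_p\circ\,m$ on $U=B_{100}\cap\{|m'|<2t\}$. This map is injective.

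Either $|m'|$ is constant, or $|m'(z)|=b|z-o|^{-2}$, where $o$ is the pole. Also $|m(z)|^2=|z|^2|m'(z)||m'(0)|$. So on $B_{100}\cap\{|m'|\le3t\}$ we have $|m|\le Ct\min(1,|z-o|)$.

The $k$-th derivatives of $Dm/|m'|$ and $\log|m'|$ are $O(|z-o|^{-k})$. Thus the normalized pullback metric differs from $I$ on this set by at most $C_Mt^2$ in $C^2$. Multiplying the difference by a cutoff function of $|m'|/t$ gives a chart of error $C_Mt^2\le e(t)$. This proves P($t$) for small $t$.

Suppose the proposition is false. Then there is a sequence of examples with $\delta/\eta\to0$ and $\varepsilon/\delta\to0$, and with heights $t\le t_*$, such that P($t'$) holds for all $t'\le t/2$ but P($t$) fails for some frame $\mathbf f$.

We suppress the index, take all limits along a fixed nonprincipal ultrafilter, and understand assertions to hold for almost all indices. Write $e=e(t)$, so that $e=o(\eta)$.

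Fix a small number $\tau=\tau(n)$, to be chosen last. **The constants $C,c,\theta$ are independent of $\tau$.** The constants in $O(\cdot)$ may depend on $\tau$ and on the sequence.

### Step 1. A limiting Riemann domain

Let $\theta$ be the constant of Lemma 4 for $B_{20}\Subset B_{30}$, and put $s_0=\theta t/8$. Consider sequences $q$ of standard charts of height $t/2$ whose centers converge to a point $y_q\in\mathbb R^n$.

Let $w_q$ be the weak-∗ limit of $\min(\lambda/s_0,1)^a$. It is superharmonic. Indeed, the corresponding truncations of the supersolutions in Lemma 2 are bounded in $H^1_{\rm loc}$, and their coefficients converge uniformly to $I$. Let $v_q$ be the convolution of $w_q$ with a fixed smooth probability density supported in $B_1$.

Consider pairs $(x,q)$ with $|x-y_q|<50$ and $v_q(x)<1$. For such a pair, $B_1(x)$ contains a point with $\lambda<s_0$. Identify $(x,q)$ with $(x,q')$ if there is an $O(e)$-link at some point of $B_{20}(x)\cap\{\lambda<2s_0\}$.

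By Lemma 4, there is then such a link at every point of this set, and $w_q=w_{q'}$ on $B_{20}(x)$. Hence the identification is an equivalence relation. It is also open and closed in $x$ wherever both pairs are defined.

The quotient is therefore a Hausdorff space $X$, with a local homeomorphism to $\mathbb R^n$ and a superharmonic function $v$ satisfying $|\nabla v|\le C$. By (∗), every point of $X$ has a representative centered within distance $1$ of it. So $X$ has the lifting property of Lemma 8.

Let $q_0$ realize the frame $\mathbf f\circ(z\mapsto\tau z)$, whose size is less than $\tau t$. Lemma 2(a) gives $v_{q_0}(0)\le C\tau^a$. Since $n\ge5$, we have $a>1$, so this is much smaller than $\tau$.

Apply Lemma 8 with $\ell=500/\tau$. The component $\Omega$ of $\{v<c\tau\}\cap\pi^{-1}(B_\ell)$ containing $(0,q_0)$ projects injectively. We regard it as a subset of $B_\ell$.

### Step 2. A large chart with a crude error bound

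Choose a maximal $1$-separated set $\{x_j\}\subset\mathbb R^n$ with $x_0=0$. For each $x_j\in\Omega$, choose a representative $q_j$ centered within distance $1$ of $x_j$. Call $j$ *inner* if $B_{20}(x_j)\subset\Omega$. In that case $q_j$ represents every point of $B_{20}(x_j)$, by uniqueness of lifts.

Put $s_1=c'\tau^{1/a}t$, with $c'$ small. Suppose that $x_j\in\Omega\cap B_{\ell-50}$ and that $\lambda_j<2s_1$ somewhere in $B_{10}(x_j)$. Then $B_{40}(x_j)\subset\Omega$ by Lemma 2(a). So every $k$ with $|x_k-x_j|<20$ is inner.

For inner $j$ and $|x_k-x_j|<14$, Lemma 4 gives maps $T_{kj}=\mathrm{id}+O(e)$ on $B_{20}(x_j)$ linking $q_j$ to $q_k$. By separation, $T_{lk}T_{kj}=T_{lj}$ on $\{\lambda_j<s_0\}$, wherever both sides are defined.

Take bump functions $\beta_k\ge0$ supported in $B_2(x_k)$ and equal to $1$ on $B_{3/2}(x_k)$. On $B_{10}(x_j)$ define
$$\Phi_j=\frac{\sum_k(\beta_k\circ T_{kj})\,T_{kj}}{\sum_k\beta_k\circ T_{kj}}.$$
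Then $\|\Phi_j-\mathrm{id}\|_3=O(e)$, and $\Phi_kT_{kj}=\Phi_j$ on $\{\lambda_j<s_0\}$. So the charts $q_j\circ\Phi_j^{-1}$ on the balls $B_6(x_j)$ agree near every common point at which one of them has $\lambda<s_1$.

Their maps therefore combine to a single map on the union of the sets $B_5(x_j)\cap\{\lambda<s_1/2\}$. Combine their tensors $h$ with the partition $\beta_j/\sum\beta_k$, using zero for indices that are not inner. By the property of $s_1$ above, the result is a chart on $B_{\ell-60}$ of height $s_1/2$, and it is $\eta/2$-separated.

Pull back by $z\mapsto z/\tau$. Since $1/a\le2/3$, we obtain a chart $q=(h,U,\Psi)$ on $B_{400}$ with
$$\text{height }c\tau^{-1/3}t,\qquad\text{error }O(e),\qquad\text{separation }c\tau\eta.$$
Moreover $\mathbf f=j^2_0(\Psi\circ S)$ for a germ $S$ with $j_0^2(S-\mathrm{id})=O(e)$. It remains to improve the error.

### Step 3. Improvement at scale $\tau$

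Put
$$s=\tau^{-1/20}t,\qquad e_1=e(\tau s)=\tau^{57/50}e,\qquad E=e_1\tau^{-1-\alpha}=\tau^{9/100}e.$$
For small $\tau$, the chart $q$ has height at least $2s$, and P($\tau s$) holds.

Cover $B_{350}$ by balls $B_j$ of radius $\tau$ with bounded overlap. Call $j$ *good* if $10B_j$ meets $\{\lambda<\theta_1s\}$, where $\theta_1$ is a small dimensional constant.

For good $j$, apply (∗) at scale $\tau$ with height $\tau s$, followed by Lemma 4 and (4). We get $\xi_j$ and $h_j$ on $30B_j$ with
$$h=h_j+\mathcal S\xi_j\ \text{ on }\{\lambda<\theta s\},\qquad\|h_j\|_2\le Ce_1,\qquad\|\xi_j\|_3=O(e).$$
These norms are at scale $\tau$. The term $O(e^2)$ in (4) has been absorbed into $h_j$.

For intersecting good balls, (K) bounds $[\nabla^3(\xi_i-\xi_j)]$ by $Ce_1$ on $\{\lambda<\theta s\}$. By Lemma 3 and (K), there are fields $\xi_{ij}=k_{ij}+\zeta_{ij}$ on $15B_j$ with
$$\xi_{ij}=\xi_i-\xi_j\ \text{ on }\{\lambda<\theta^2s\},\qquad k_{ij}\in\mathfrak g,\qquad\|\zeta_{ij}\|_3\le Ce_1.$$
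We choose them antisymmetric in $i,j$. Taking 2-jets at a point with $\lambda<\theta_1s$ shows that $|k_{ij}+k_{jl}+k_{li}|\le Ce_1$ at scale $\tau$.

Let $\Omega_1$ be the set of points of $B_{350}$ at distance less than $5\tau$ from $\{\lambda<\theta_1s\}$. Only good balls meet $\Omega_1$. Formula (10) defines a tensor $\hat h$ on $\Omega_1$, and
$$\hat h=h-\mathcal S\xi^{(1)}\ \text{ on }\Omega_1\cap\{\lambda<\theta^2s\},\qquad\xi^{(1)}=\sum_{j\ \rm good}\chi_j\xi_j.$$
Put $F=\mathbf 1_{\Omega_1}\mathcal W\hat h$. By Lemma 7, $[F]\le Ce_1$ on each $B_j$, at scale $\tau$. We claim that, at unit scale,
$$[F]\le CE,\qquad\int_{B_\rho(x)}|F|\le Ce_1\rho^{n-2}\quad(\rho\ge\tau).\tag{11}$$

On $\Omega_1\cap\{\lambda<\theta^2s\}$ we have $F=\mathcal Wh$, which differs from $W(I+h)$ by quadratic terms. By (5), this part of $F$ has Morrey norm $O(\varepsilon t^{6/5})+O(e^2)=o(e)$.

For the remaining part, let $\phi$ be a Lipschitz function of $\log\lambda$ that equals $0$ on $\{\lambda\le\theta^2s/2\}$ and $1$ on $\{\lambda\ge\theta^2s\}$. By Lemma 2(a), we can choose $\theta_1$ so that $\phi$ vanishes on half of every good ball. Then (3) and Poincaré's inequality give
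$$\int_{B_j}|F|^2\phi^2\le Ce_1^2\tau^{-2}\int_{B_j}|\nabla\phi|^2,\qquad\int_{B_j}|F|\phi^2\le Ce_1\int_{B_j}|\nabla\phi|^2.$$
Sum over the good balls meeting $B_\rho(x)$ and use Lemma 2(c). For $\rho\ge\tau$, the two sums are at most $Ce_1^2\tau^{-2}\rho^{n-2}$ and $Ce_1\rho^{n-2}$. For $\rho\le\tau$, use the bound at scale $\tau$. This proves (11).

### Step 4. Filling the complement of $\Omega_1$

Let $A$ be a large dimensional constant, fixed in Step 5, and put $G=\bar B_{200}\cap\{\lambda\le At\}$. Now let $\{B_j\}$ be a Whitney cover of $\bar B_{200}$ for $G$, with $r_0=\tau$ and $100B_j\subset B_{300}$. Its smallest radius is $\tau'=c\tau$.

Let $\varrho$ be a mollifier supported in $B_{\tau'}$ that preserves quadratic polynomials. Let $K$ be the set of $z$ such that $\lambda\ge\theta_1s$ throughout $B_{\tau'}(z)$. Then $\varrho*\hat h$ is defined near every point of $B_{300}\setminus K$. Put
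$$F^\sharp(z)=\operatorname{mean}_{B_{\tau'}(z)}|F|,\qquad I_j=\int_{20B_j}|F|.$$

*Claim.* There are points $y_j\in B_j$ with the following property. For all pairwise intersecting $B_i,B_j,B_l$, with repetitions allowed, the triangle $\Delta=y_iy_jy_l$ misses $K$ and satisfies $\int_\Delta F^\sharp\le Cr_l^{2-n}I_l$.

To prove this, choose the points independently and uniformly. Any fixed convex combination of the vertices has density at most $Cr_l^{-n}$. Hence the expectation of $\int_\Delta F^\sharp$ is at most $Cr_l^{2-n}I_l$.

Using a net in the parameter triangle, we also see that $\Delta$ meets a given ball of radius $r$ with probability at most $C(r/r_l)^{n-2}$. By (6) and Lemma 2(d), it meets $K$ with probability at most $C\tau^{a/20}\log(1/\tau)$.

Each bad event is independent of all but $d=d(n)$ others. Its probability is below $1/(4d)$ if the constant in the claim is large and $\tau$ is small. Under these conditions the Lovász local lemma says that, with positive probability, no bad event occurs. The claim follows.

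Define
$$k_{ij}=\int_{[y_i,y_j]}\mathcal A(\varrho*\hat h)\in\mathfrak g.$$
Off $K$ we have $|\varrho*F|+\tau|\nabla\varrho*F|\le CF^\sharp$. So Stokes' theorem and (9) give
$$r_l^{-3}\sup_{B_l}|k_{ij}+k_{jl}+k_{li}|\le CH_l,\qquad H_l:=\tau^{-1}r_l^{1-n}I_l.$$

By (11), $H_l\le Ce_1/(\tau r_l)$. Summing over balls of radius at most $\rho$ that meet a given ball of radius $\rho$, we also have
$$\sum r_l^nH_l^2\le Ce_1\tau^{-2}\sum I_l\le Ce_1^2\tau^{-2}\rho^{n-2}.$$
The first bound handles test balls that meet a larger Whitney ball, and the second handles all other test balls. Together they give
$$\Big[\sum H_l\mathbf 1_{B_l}\Big]\le CE.\tag{12}$$

Call $j$ *near* if $B_j$ meets $G$. In that case $r_j=\tau'$ and $100B_j\subset\Omega_1$. Use Lemma 6 to write $\hat h=h_j+\mathcal S\xi_j$ on $10B_j$, normalized by $k_{y_j}(\varrho*\xi_j)=0$. For all other $j$, put $h_j=0$.

Put $\xi_{ij}=\xi_i-\xi_j$ if both indices are near, and $\xi_{ij}=k_{ij}$ otherwise. In the first case, (9) shows that $\zeta_{ij}=\xi_{ij}-k_{ij}$ satisfies
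$$\mathcal S\zeta_{ij}=h_j-h_i,\qquad k_{y_j}(\varrho*\zeta_{ij})=-\int_{[y_i,y_j]}\mathcal A(\varrho*h_i).$$
By (K) and Lemma 6, at scale $\tau'$,
$$\|h_j\|_2+\|\zeta_{ij}\|_3\le C[F]_{30B_j},\qquad\|h_j\|_{H^2}+\|\zeta_{ij}\|_{H^3}\le C\|F\|_{L^2(30B_j)}.$$

Define $\tilde h$ on $B_{200}$ by (10), and apply Lemma 7(b). For the terms $h_j$ and $\zeta_{ij}$, use the first estimate on balls of radius at most $\tau'$, and sum the squares of the second on larger balls. For the remaining terms use (12). We obtain
$$[\mathcal W\tilde h]_{B_{200}}\le CE.$$
By Lemma 7(a), $\tilde h=h-\mathcal S\xi^{(2)}$ on $B_{200}\cap\{\lambda<At\}$, for a field $\xi^{(2)}$ defined on all of $B_{200}$. All radii are at least $\tau'$, so $\|\tilde h\|_2+\|\xi^{(2)}\|_3=O(e)$.

### Step 5. Conclusion

By Lemma 6 and (K), there are $h'$ and $\xi$ on $B_{180}$ with
$$\|h'\|_2\le CE,\qquad\|\xi\|_3=O(e),\qquad h=h'+\mathcal S\xi\ \text{ on }\{\lambda<At\}.$$
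Restrict $\Psi$ to $\{\lambda<At\}$, replace $h$ everywhere by $h'+\mathcal S\xi$, and pull back by $(\mathrm{id}+\xi)^{-1}$. By (4), this gives a $c\tau\eta$-separated chart on $B_{170}$ of height $A t/2$ and error at most $CE$.

Choose $A$ so that Lemma 5 makes its restriction to $B_{150}\cap\{\lambda<2t\}$ a $2\eta$-separated chart.

The frame $\mathbf f$ differs from the 2-jet of this chart by a jet $\mathrm{id}+O(e)$. That jet is conformal to first order for a metric within $CE$ of $I$. So it is the jet of $m\circ Q$, where $m=\mathrm{id}+O(e)$ is Möbius and $Q$ is quadratic with $\|Q-\mathrm{id}\|_3\le CE$.

Pulling back by $m\circ Q$ gives an $\eta$-separated chart on $B_{100}$ of height $t$ that realizes $\mathbf f$. Its error is at most $C\tau^{9/100}e$, which is less than $e$ for small $\tau$. This contradiction proves Proposition 9. ∎

## 7. Proof of the Theorem

We choose dimensional constants $A_1,N,t_*,K$, in this order, each sufficiently large. We then take $\delta=c\eta$ and $\varepsilon=c\delta$ with $c=c(n)$ small. Since $\eta=c_*Y^{n/2}$, the hypothesis of Lemma 1 becomes that of the Theorem.

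Put $e=e(t_*)$. In this section, constants in $O(\cdot)$ depend only on $n$ and $N$ until $K$ has been fixed.

Call a point *low* if $\lambda<\sqrt{t_*}$. For large $t_*$, Lemma 4 applies at low points in all the comparisons at height comparable to $t_*$ below. Since $R\ge1$, Lemma 2(a) and (c) give a constant $C_0=C_0(n)$ with the following property.

**(†)** Suppose a standard chart of height $t_*$ has $\lambda=O(1)$ at its center. Then every ball of radius $r\ge1/(10N)$ within distance $50$ of the center contains a point with $r\lambda\le C_0/10$.

### Systems

A *system* consists of a metric $\mathbf g$ on the standard $S^n$, with distance $d$, and the following data for every $x\in S^n$:

- a diffeomorphism $\psi_x$ from a neighborhood of $x$ onto $B_{90}$, with $\psi_x(x)=0$, which distorts lengths by a factor of at most $1.01$;
- a standard chart $q_x$ of height $t_*$, centered at a point of $B_1$ where $\lambda\le C_0$.

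Whenever $d(x,y)<10$, we require a Möbius map $m_{yx}$ within $0.01$ of a Euclidean isometry in $C^2(B_{50})$. We also require a map $T_{yx}$ on $B_{20}$ that links $q_x$ to $q_y$ at all low points. These must satisfy
$$\|T_{yx}-m_{yx}\|_{C^2(B_{20})}\le Ce,\qquad\|\psi_y\psi_x^{-1}-m_{yx}\|_{C^2(B_{20})}\le Ke,\tag{13}$$
where $C$ depends only on $n$, and not on $N$ or $K$.

**Replacement.** Suppose we have $\mathbf g$ and $\psi_x$ as above, with $\psi_y\psi_x^{-1}=\tilde m_{yx}+O(e)$ for Möbius maps $\tilde m_{yx}$ within $0.005$ of isometries. Suppose we also have charts $\tilde q_x$ on $B_{90}$ with error $O(e)$, height $c_Nt_*$ and separation $c_N\eta$. Assume that each $\tilde q_x$ has a point of $B_1$ with $\lambda\le C_0$, at which it is linked to $\tilde q_y$ with 2-jet $\tilde m_{yx}+O(e)$.

Choose $q_x$ by (∗) at that point. By Lemma 4,
$$\Psi_x=\tilde\Psi_x\circ(\mathrm{id}+O(e))\tag{14}$$
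at the points of $B_{40}$ where either side is low. Composing links gives a link from $q_x$ to $q_y$. Choose a Möbius map $m_{yx}$ within $Ce$ of its 2-jet, and apply Lemma 4 to $q_x$ and $q_y\circ m_{yx}$. This gives (13) if $K$ is large. So these data produce a system.

**The initial system.** Give $S^n=\mathbb R^n\cup\{\infty\}$ the round metric of radius $N$, with equator $|z|=1$. Let the $\psi_x$ be stereographic coordinates, isometric at $x$. Let $\iota$ be the inversion in the unit sphere.

Take a standard chart $q^+$ centered at $0$ with $\lambda(0)=1$. By (†) and (∗), there is a standard chart $q^-$ linked to $q^+\circ\iota$ at a point near the unit sphere where $\lambda\le C$.

Apply Lemma 4 along chains of boundedly many small balls. This gives $Ce$-links from $q^+$ to $q^-\circ\iota$ at all low points of $\{1/2<|z|<2\}$. Put $\tilde q_x=q^+\circ\psi_x^{-1}$ for $|x|\le1$, and $\tilde q_x=q^-\circ\iota\circ\psi_x^{-1}$ otherwise. By (†), replacement applies and gives a system.

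**Refinement.** Given a system, take a maximal $1$-separated set $\{x_j\}\subset S^n$. Take a partition of unity $\chi_j$ supported in the balls $B(x_j,2)$ and bounded in $C^2$ in the coordinates $\psi_x$. We abbreviate the subscript $x_j$ to $j$. On $B(x,5)$ put
$$\hat\psi_x=\sum_j\chi_j\,m_{xj}\circ\psi_j=\psi_x+O(Ke).$$

The links $T_{yx}T_{xj}$ and $T_{yj}$ differ by $O(Ke)$ at a low point, so they coincide there by separation. Hence $m_{yx}m_{xj}=m_{yj}+O(e)$, with no factor $K$.

Now expand $m_{yx}$ about the weighted mean $\hat\psi_x$. The linear terms cancel. For $d(x,y)\le3$ we obtain
$$\hat\psi_y=m_{yx}\circ\hat\psi_x+O(e+K^2e^2)\quad\text{in }C^2(B(x,1)).$$
We may assume $K^2e\le1$, so this error is $O(e)$.

Define $\mathbf g'=N^2\sum\chi_j\hat\psi_j^*I$. In the coordinate $\hat\psi_x$, it equals $N^2(\rho_x^2I+O(e))$. Here $\rho_x^2=\sum\chi_j|m_{jx}'|^2$ lies in $[0.9,1.1]$ and has gradient at most $C$. Set
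$$s_x(z)=\hat\psi_x(x)+\frac z{N\rho_x(x)},\qquad\psi_x'=s_x^{-1}\hat\psi_x,\qquad\tilde q_x=q_x\circ s_x,\qquad\tilde m_{yx}=s_y^{-1}m_{yx}s_x.$$
The maps $\psi'_x$ distort $\mathbf g'$-lengths by at most $1+C/N$. The maps $\tilde m_{yx}$ are within $C/N$ of isometries, and $\psi_y'\psi_x'^{-1}=\tilde m_{yx}+O(e)$. By (†), replacement applies and gives a new system with the same constants.

We thus obtain systems indexed by $k\ge0$, whose distances satisfy $N/2\le d_{k+1}/d_k\le2N$. From now on $K$ is fixed and absorbed in $O(\cdot)$.

### Terminal charts

Let $\sigma_k(x)=\inf_{B_1}\lambda_{k,x}$. By (14), $\sigma_k(x)\le2N\sigma_{k+1}(x)$. Fix $\sigma_*>0$ smaller than $\inf_x\sigma_0(x)$, and sufficiently small depending on $(M,g)$.

Call $(k,x)$ *terminal* if the following hold:

- $\sigma_k(x)<\sigma_*$, and $\Psi_{k,x}$ is defined on all of $B_{30}$;
- in normal coordinates on a ball of radius $O(\sigma_*)$ in $M$, the map $\sigma_k(x)^{-1}\Psi_{k,x}$ is within $10^{-3}$ of a Euclidean isometry in $C^1(B_{30})$.

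**Lemma 10.** *If $\sigma_{k+1}(x)<\sigma_*$ and $\sigma_{k+1}(x)\le\sigma_k(x)$, then $(k+1,x)$ is terminal.*

*Proof.* Choose a point of $B_1$ with $\lambda_{k,x}\le2\sigma_k(x)\le4N\sigma_*$. At this point, compare $q_{k,x}$ with the chart of Step 0, of a fixed small height $t_0\gg N\sigma_*$. Lemma 4 gives
$$\Psi_{k,x}=\exp_p\circ\,m\circ(\mathrm{id}+O(e))$$
on $B_2$, wherever the conformal factor of either side is below $\theta t_0$.

Suppose $m$ has a pole $o$ with $|o|\le A_1/N$, and write $|m'|=b|z-o|^{-2}$. The chosen point shows that $b\le C\sigma_k(x)$. Evaluating at $|z|=1/2$ then gives $\sigma_k(x)\le10b$. But (14) gives $\sigma_{k+1}(x)\ge cNb/A_1^2$. For $N\gg A_1^2$ this contradicts the hypothesis.

So any pole is at distance more than $A_1/N$ from $0$. Then $Dm$ has relative oscillation at most $C/A_1$ on $B_{50/N}$, and $|m'|\le CN\sigma_*$ there. The conclusion follows from (14). ∎

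Suppose $(k,x)$ is terminal and $d_k(x,y)<5$. By (13) and (14), $\sigma_k(y)$ is within $5\%$ of $\sigma_k(x)$, and $\sigma_{k+1}(y)\le2\sigma_k(x)/N$. By Lemma 10 and induction, $(j,y)$ is terminal for every $j>k$, and $\sigma_j(y)$ decays geometrically.

### The covering map

Let
$$\Omega=\{x\in S^n:\sigma_k(x)<\sigma_*\text{ for some }k\}.$$
For $x\in\Omega$, the first such $k$ is terminal by Lemma 10, and it satisfies
$$\sigma_k(x)\ge\sigma_*/(2N).\tag{15}$$
Hence $\Omega$ is open. It is also nonempty. Indeed, given any $(k,x)$, choose $y$ so that $\psi_{k,x}(y)$ nearly realizes $\sigma_k(x)$. Then $\sigma_{k+1}(y)\le2\sigma_k(x)/N$, and we can iterate.

For $y\in\Omega$ define $\Pi(y)=\lim_k\Psi_{k,y}(0)$. Summing a geometric series shows that the limit exists. It also shows that, for terminal $(k,x)$ and $d_k(x,y)<3$,
$$\operatorname{dist}_g\big(\Pi(y),\Psi_{k,x}(\psi_{k,x}(y))\big)=O(e)\,\sigma_k(x).\tag{16}$$
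In particular, $\Pi$ is continuous.

For terminal $(k,x)$, the map $\Pi$ is injective on the $d_k$-ball $B(x,1)$. To see this, take distinct $y,z$ in that ball, and let $j\ge k$ be the first index with $d_j(y,z)\ge1/N$. Then $d_j(y,z)<2$. Apply (16) to $(j,y)$ if $j>k$, and to $(k,x)$ if $j=k$. Since $e$ is small, it gives $\Pi(y)\ne\Pi(z)$.

By invariance of domain and (16), the image of this ball contains the $g$-ball of radius $\sigma_k(x)/2$ about $\Pi(x)$. By (15), $\Pi$ therefore has a continuous section through each $x\in\Omega$, defined on the ball of the fixed radius $\sigma_*/(4N)$ about $\Pi(x)$. Balls of half that radius are evenly covered.

So $\Pi:\Omega\to M$ is a covering map. This proves the first assertion of the Theorem.

### Finite fundamental group

If $\pi_1(M)$ is finite, each component of $\Omega$ is compact. It is then open and closed in $S^n$, so $\Omega=S^n$. By compactness, there is a single $k$ for which every $(k,x)$ is terminal.

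Embed $M$ isometrically in a Euclidean space; we may assume this was done before $\sigma_*$ was chosen. Using the partition of unity of generation $k$, form
$$\sum_j\chi_j\;\Psi_{k,x_j}\circ\psi_{k,x_j}.$$
By (13), in the coordinate $\psi_{k,x}$, each map being averaged has the form $\Psi_{k,x}\circ(\mathrm{id}+O(e))$, with the error measured in $C^1$. So the differential of the average at $x$ is within $\sigma_k(x)/10$ of $d\Psi_{k,x}(0)$.

Composing with the nearest-point projection to $M$ gives a smooth local diffeomorphism $S^n\to M$. Since $S^n$ is compact and simply connected, this map is the universal covering. ∎

## References

[A] K. Akutagawa, *Yamabe metrics of positive scalar curvature and conformally flat manifolds*, Differential Geom. Appl. 4 (1994).

[ACR] R. Avalos, A. Cogo, A. Royo Abrego, *Bach-flat metrics and global regularity of conformal structures*, arXiv:2610.35257.

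[BC] V. Bour, G. Carron, *Optimal integral pinching results*, arXiv:1203.0384.

[CC] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997), Appendix 1.

[CF] F. Chiarenza, M. Frasca, *Morrey spaces and Hardy–Littlewood maximal function*, Rend. Mat. Appl. 7 (1987).

[CGY] S.-Y. A. Chang, M. Gursky, P. Yang, *A conformally invariant sphere theorem in four dimensions*, Publ. Math. IHÉS 98 (2003).

[CM] M. Costabel, A. McIntosh, *On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains*, arXiv:0808.2614, §3.

[CWY] E. Chen, G. Wei, R. Ye, *Ricci flow and a sphere theorem for $L^{n/2}$-pinched Yamabe metrics*, Adv. Math. 393 (2021).

[CZ] B.-L. Chen, X.-P. Zhu, *A conformally invariant classification theorem in four dimensions*, arXiv:1206.5051.

[G] M. Gursky, *The Weyl functional, de Rham cohomology, and Kähler–Einstein metrics*, Ann. of Math. 148 (1998).

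[GW] M. Grüter, K.-O. Widman, *The Green function for uniformly elliptic equations*, Manuscripta Math. 37 (1982).

[HV] E. Hebey, M. Vaugon, *Effective $L_p$ pinching for the concircular curvature*, J. Geom. Anal. 6 (1996).

[K] N. Kuiper, *On conformally-flat spaces in the large*, Ann. of Math. 50 (1949).

[La] M. Lai, *Normalized Weyl energy and the differential topology of four-manifolds*, arXiv:2611.30761.

[LUY] M. Lesourd, R. Unger, S.-T. Yau, *The positive mass theorem with arbitrary ends*, arXiv:2103.02744.

[SY] R. Schoen, S.-T. Yau, *Conformally flat manifolds, Kleinian groups and scalar curvature*, Invent. Math. 92 (1988).
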